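\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\let\Re\undefined
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fgg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
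\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Rankin--Selberg Subconvexity via a Large Sieve over Varying Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ and $\pi'$ be unitary cuspidal automorphic representations of $\GL_2$ over a number field, with arbitrary central characters. We prove that
$L(1/2,\pi\times\pi')\ll C(\pi')^{A}C(\pi)^{\frac12-\frac1{12}+\eps}$
unless $L(s,\Ad\pi)$ has a zero within $O(1/\log C(\pi))$ of $s=1$. The non-dihedral exceptions of conductor at most $Q$ lie in $O(\log\log Q)$ twist classes. Earlier savings, valid without exception, are $1/64$ (Humphries--Yang) and $1/60$ (Yang). The proof uses no subconvex bound as input. It averages the dual moment over the amplifier by a large sieve for newforms of varying level.
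\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a number field $F$. For unitary cuspidal automorphic representations $\pi,\pi'$ of $\GL_2/F$ with analytic conductors $C(\pi),C(\pi')$, convexity gives $L(1/2,\pi\times\pi')\ll (C(\pi)C(\pi'))^{1/2+\eps}$. This paper concerns the size of the saving $\delta$ in
\begin{equation}\label{eq:scp}
L(1/2,\pi\times\pi')\ll_{F,\eps} C(\pi')^{A}C(\pi)^{\frac12-\delta+\eps}.
\end{equation}

Over $\mathbb{Q}$, power savings in the weight or the level of $\pi$ go back to \cite{Sar01,KMV02,Mic04,HM06}. Michel and Venkatesh \cite{MV10} proved \eqref{eq:scp} over every $F$ with some $\delta>0$. Humphries and Yang \cite[Theorem A]{HY26} made this explicit with $(A,\delta)=(5/2,1/64)$, and Yang \cite[Theorem C]{Yan26} reached $\delta=1/60$ with an unspecified $A$. Both values are decided by the case in which the central character $\omega$ of $\pi$ has conductor as large as $C(\pi)$. There the proofs rest on a Burgess-type bound for twists by $\omega$, applied to one form at a time.

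\subsection{The Main Results}

Let $R>0$. We call $\pi$ \emph{$R$-exceptional} if $L(s,\Ad\pi)$ has a zero in the disc
\[
|s-1|\leq R/\log (3C(\pi)).
\]

\begin{thmx}\label{A}
There is a constant $A=A(F)$, and for every $\eps>0$ a constant $R=R(F,\eps)$, with the following property. If $\pi$ and $\pi'$ are unitary cuspidal automorphic representations of $\GL_2/F$ and $\pi$ is not $R$-exceptional, then
\begin{equation}\label{eq:main}
L(1/2,\pi\times\pi')\ll_{F,\eps} C(\pi')^{A}C(\pi)^{\frac12-\frac1{12}+\eps}.
\end{equation}
\end{thmx}

Nothing is assumed about central characters, ramification or Archimedean types. Theorem \ref{A} is deduced from an inequality that holds for every $\pi$. Write $\lambda_\pi(\fp)$ for the normalized Hecke eigenvalues, and put $\vartheta=7/64$.

\begin{thmx}\label{B}
Let $\pi$ and $\pi'$ be unitary cuspidal automorphic representations of $\GL_2/F$, let $\omega$ be the central character of $\pi$, and let $L\geq 1$. Then
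\begin{multline*}
|L(1/2,\pi\times\pi')|^2\Big(\sum_{L<\N\fp\leq 2L}|\lambda_\pi(\fp)|\Big)^2
\ll_{F,\eps} C(\pi')^{A}(C(\pi)L)^{\eps}\\
\times\Big[C(\pi)L^{1+2\vartheta}+C(\pi)^{\frac12+\vartheta}C(\omega)^{-\vartheta}\big(L^3+L^{\frac32}C(\omega)^{\frac12}\big)\Big].
\end{multline*}
\end{thmx}

\begin{remark}
One would like \eqref{eq:main} for all $\pi$, and we have not proved this. For an exceptional $\pi$, Theorem \ref{B} gives a saving only insofar as the sum over primes is large, and we claim no improvement on \cite{Yan26}. We do not compute $A$. The implied constants are ineffective because Siegel's theorem is used.
\end{remark}

\subsection{Two Unconditional Consequences}

The exceptions are as sparse as Landau--Siegel zeros are in the Landau--Page theorem.

\begin{corx}\label{C}
Let $\eps>0$ and $Q\geq 100$. There is a set of $O_{F,\eps}(\log\log Q)$ cuspidal representations of $\GL_n/F$, $n\leq 3$, such that \eqref{eq:main} holds for all $\pi'$ and all $\pi$ with $C(\pi)\leq Q$ whose adjoint lift has no constituent in this set. In particular, \eqref{eq:main} holds for all non-dihedral $\pi$ with $C(\pi)\leq Q$ outside $O_{F,\eps}(\log\log Q)$ classes under character twists.
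\end{corx}

\begin{corx}\label{D}
Fix unitary cuspidal automorphic representations $\pi_0,\pi'$ of $\GL_2/F$. For every unitary Hecke character $\xi$,
\[
L(1/2,\pi_0\times\pi'\otimes\xi)\ll_{F,\pi_0,\pi',\eps}C(\xi)^{\frac56+\eps}.
\]
\end{corx}

\begin{remark}
If $\pi$ is dihedral, then $L(s,\Ad\pi)$ is a product of Hecke $L$-functions. Whenever these have a uniform zero-free half-plane, of the kind announced in \cite{OAI26,Liu26}, $\pi$ is not exceptional for large $C(\pi)$. We make no use of those preprints.
\end{remark}

\subsection{Discussion of the Proof}

We describe the case $C(\omega)\asymp C(\pi)=C$, with $\pi'$ fixed, and ignore factors $C^\eps$. Let $\chi$ be the inverse of the product of the two central characters.

\subsubsection{The Dual Moment}
We start from the amplified period of \cite{MV10}. It leads to the dual moment studied in \cite{Zac20,HY26}, and for Eisenstein $\pi'$ in \cite{BK19,Yan26}. If $|\lambda_\pi(\fp)|$ is about $1$ on average over $\N\fp\asymp L$, the resulting inequality is roughly
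\begin{multline*}
|L(1/2,\pi\times\pi')|^2\ll \frac{C}{L}\\
+\frac{C^{1/2}}{L^3}\sum_{\fp_1\neq\fp_2}\ \sum_{\sigma\text{ of level }\fp_1\fp_2}
|L(\tfrac12,\sigma\times\Ad\pi')|^{\frac12}|L(\tfrac12,\sigma)|^{\frac32}|L(\tfrac12,\sigma\otimes\chi)|.
\end{multline*}
In \cite{HY26} the last $L$-value is bounded pointwise and each level is treated separately. With an amplifier on primes, that method would give $\delta=1/40$.

\subsubsection{Averaging over the Level}
We regard all these $\sigma$ as one family, of size $L^4$. A large sieve over varying levels shows that the second moment of $L(1/2,\sigma\otimes\chi)$ is $O(L^4+LC)$. It also bounds the second moment of $L(1/2,\sigma\times\Ad\pi')$ and the sixth moment of $L(1/2,\sigma)$ by $L^4$. H\"older's inequality gives
\[
|L(1/2,\pi\times\pi')|^2\ll CL^{-1/2}+C^{1/2}L,
\]
and we take $L=C^{1/3}$. An amplifier on squares of primes produces only $L^2$ levels of size $L^4$, and then the large sieve saves nothing. This is why we need large eigenvalues at primes. The benefit of such information to amplification was already seen in \cite{DFI94}.

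\subsubsection{The Large Sieve}
We need the optimal constant $Q^2+X$ for levels up to $Q$ and sums of length $X$, which is beyond the Rankin--Selberg method of \cite{DK00,TZ21}. We obtain it by unfolding from a large sieve on $\PP^1(F)$. For $F=\mathbb{Q}$ the latter is a variant of a theorem of Young \cite{You22}. Our proof follows his strategy: it alternates a functional equation with the divisor switching of \cite{CIS11}, and cancels a polar term in each step. To work over any $F$, we let the height function vary and use the functional equation of Eisenstein series.

\subsection{Outline of the Paper}
\begin{itemize}
\item In \S\ref{sec2} we list the standard results that we use.
\item In \S\ref{sec3} we prove the large sieve on $\PP^1(F)$.
\item In \S\ref{sec4} we transfer it to newforms and bound three moments.
\item In \S\ref{sec5} we choose test vectors.
\item In \S\ref{sec6} and \S\ref{sec7} we estimate the dual side, locally and then globally.
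\item In \S\ref{sec8} we prove the results stated above.
\end{itemize}

\section{Some Preliminaries}\label{sec2}

\subsection{Notation}
Let $\OO$, $\A$ and $\N$ be the ring of integers, the adele ring and the absolute norm of $F$, and let $\psi$ be the standard character of $F\backslash\A$. Let $G=\GL_2$, with center $Z$, Borel subgroup $B$, unipotent radical $N$ and standard maximal compact subgroup $K=K_\infty K_{\fin}$. Let $K_0(\fn)\subset K_{\fin}$ be the Hecke congruence subgroup. Put
\[
a(y)=\begin{pmatrix}y&\\&1\end{pmatrix},\quad
n(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\quad
\bar n(x)=\begin{pmatrix}1&\\x&1\end{pmatrix},\quad
w=\begin{pmatrix}&-1\\1&\end{pmatrix},
\]
and $\hgt(zn(x)a(y)k)=|y|$. We give $[\overline G]=Z(\A)G(F)\backslash G(\A)$ its probability measure.

Implied constants may depend on $F$ and $\eps$, and $\eps$ may change from line to line. An exponent written $O(1)$ depends only on $F$. A bounded factor at each prime divisor of $\fn$ costs $O(\N\fn^\eps)$, and we absorb such factors without comment.

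\subsection{Hecke Operators}
Every local component of a unitary cuspidal representation of $G$ is $\vartheta$-tempered \cite{KS03,BB11}. For a prime $\fp$ with uniformizer $\varpi$, let $t_\fp$ be right translation by $a(\varpi^{-1})$, let $e_\fp$ be averaging over $K_\fp$, and put $e'_\fp=t_\fp e_\fp t_\fp^{-1}$. On the spherical vector of an unramified unitary generic representation $\tau_\fp$,
\begin{equation}\label{eq:hecke}
e_\fp t_\fp^{\pm1}\ \text{ acts by a scalar of modulus }\ |\lambda_\tau(\fp)|\frac{\N\fp^{1/2}}{\N\fp+1}.
\end{equation}

\subsection{The Edge of the Critical Strip}
Let $\tau$ be a unitary cuspidal representation of $G$. Let $\alpha_\tau(\fp)$ be the maximum of $1$ and the moduli of its local roots at $\fp$. The automorphy of the symmetric cube \cite{KS02} and the bounds for Rankin--Selberg $L$-functions in \cite{Bru06,Li10} give
\begin{equation}\label{eq:six}
\prod_\fp\big(1+\alpha_\tau(\fp)^6\N\fp^{-1-\delta}\big)\ll_\delta C(\tau)^\eps\qquad(\delta>0).
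\end{equation}
For $\tau$ as above and a unitary Hecke character $\xi$, we also use
\begin{equation}\label{eq:edge}
C(\tau)^{-\eps}\ll L(1,\Ad\tau)\ll C(\tau)^\eps,\qquad L(1,\xi)^{-1}\ll C(\xi)^\eps.
\end{equation}
The lower bounds are those of Hoffstein--Lockhart \cite{HL94} and Siegel.

Suppose that $\varphi\in\tau$ has Whittaker function $\prod_vW_v$, with $W_v$ normalized spherical outside a finite set $S$. By the Rankin--Selberg method, $\|\varphi\|^2$ equals $L(1,\Ad\tau)\prod_{v\in S}\|W_v\|^2$ up to a bounded factor for each place of $S$. Here $\|W_v\|$ is the norm in the Kirillov model.

\subsection{Whittaker Functions}
Let $\mathcal S$ denote a local Sobolev norm of sufficiently large fixed order, as in \cite[\S2]{MV10}. For a $\vartheta$-tempered unitary generic $\tau_v$, \cite[Proposition 3.2.3]{MV10} gives
\begin{equation}\label{eq:whit}
W(a(y))\ll \mathcal S(W)\min\{|y|^{\frac12-\vartheta-\eps},|y|^{-2}\}.
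\end{equation}
At a finite place, $\mathcal S(W)/\|W\|$ is bounded by a fixed power of the level of $W$.

Let $v$ be real. By the formula for the Casimir operator, the generator of $\bar n$ acts in the Kirillov model by a constant multiple of
\begin{equation}\label{eq:kir}
y^{-1}\big(y\partial_y-\tfrac12-\nu_1\big)\big(y\partial_y-\tfrac12-\nu_2\big),\qquad
(1+|\nu_1|)(1+|\nu_2|)\ll C(\tau_v)^{1/[F_v:\mathbb R]}.
\end{equation}
At a complex place the same holds for the holomorphic and antiholomorphic generators. Thus the Lie algebra acts by differential operators whose coefficients are polynomially bounded in $C(\tau_v)$.

For each $v\mid\infty$ fix a nonzero $\beta_{0,v}\in C_c^\infty(F_v^\times)$ with $\beta_{0,v}\geq0$. The \emph{standard vector} $\varphi_\tau\in\tau$ is the normalized new vector at the finite places and has Kirillov function $\beta_{0,v}$ at $v\mid\infty$. Its Whittaker function at $a(y)$ is $\lambda_\tau(\fm)\N\fm^{-1/2}\beta_0(y_\infty)$, where $\fm$ is $y_{\fin}$ times the different. Let $\mathcal D$ be a fixed element of degree $j$ in the enveloping algebra. The preceding remarks and the Sobolev inequality for cusp forms \cite[\S2.4]{MV10} give
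\begin{equation}\label{eq:sob}
\|\mathcal D\varphi_\tau\|\ll C(\tau)^\eps C(\tau_\infty)^{O(j)},\qquad
\mathcal D\varphi_\tau(g)\ll \frac{C(\tau)^{O(j+1)}}{1+\hgt(g)}.
\end{equation}

\section{A Large Sieve on the Projective Line}\label{sec3}

\subsection{Statement}
For $\xi=(\xi_1,\xi_2)\in F_v^2$ let $\|\xi\|_v=\max_i|\xi_i|_v$ if $v<\infty$, and $\|\xi\|_v=(|\xi_1|^2+|\xi_2|^2)^{[F_v:\mathbb R]/2}$ if $v\mid\infty$. On $\PP^1(F_v)$ put
\[
d_v(\xi,\xi')=|\det(\xi,\xi')|_v/\|\xi\|_v\|\xi'\|_v\leq1.
\]
Each $g\in G(\A)$ defines a height on $\PP^1(F)$ by
\[
h_g(x)=|\det g|^{-1}\prod_v\|xg_v\|_v^2.
\]
For $x\neq x'$, let $\fa(x,x')$ be the integral ideal such that $xg\equiv x'g\pmod{\fd}$ if and only if $\fd\mid\fa(x,x')$. The product formula gives
\begin{equation}\label{eq:prod}
\N\fa(x,x')=\sqrt{h_g(x)h_g(x')}\prod_{v\mid\infty}d_v(xg_v,x'g_v).
\end{equation}
In particular $h_g(x)h_g(x')\geq1$.

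Give $\PP=\prod_{v<\infty}\PP^1(F_v)$ its $K_{\fin}$-invariant probability measure. A function on $\PP$ has \emph{level} $\fn$ if it factors through $\PP^1(\OO/\fn)$. This set has $\nu(\fn)=\N\fn\prod_{\fp\mid\fn}(1+\N\fp^{-1})$ elements. Let $U_\fn$ consist of the functions of level $\fn$ that are orthogonal to all functions whose level properly divides $\fn$. The spaces $U_\fn$ are mutually orthogonal, and their reproducing kernels $k_\fn$ satisfy
\begin{equation}\label{eq:ker}
\sum_{\fn\mid\fd}k_\fn(\xi,\xi')=\nu(\fd)\mathbf 1_{\xi\equiv\xi'\ (\fd)}.
\end{equation}

Let $\Delta(Q,X)$ be the least constant such that
\[
\sum_{h_g(x)\leq X}\Big|\sum_{\N\fn\leq Q}u_\fn(xg_{\fin})\Big|^2\leq\Delta(Q,X)\sum_{\N\fn\leq Q}\|u_\fn\|^2
\]
for all $g\in G(\A)$ and all $u_\fn\in U_\fn$. It increases in both variables. A single point $x$ contributes at most $\sum_{\N\fn\le Q}\dim U_\fn\ll Q^2$ to it.

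\begin{thm}\label{thm:P1}
For $Q,X\geq1$ we have $\Delta(Q,X)\ll Q^\eps(Q^2+X)$.
\end{thm}

\subsection{Rescaling}
\begin{lemma}\label{lem:scale}
Let $g\in G(\A)$.
\begin{enumerate}
\item[(a)] Given a class in $\PP^1(\OO/\fe)$, there is $g'$, equal to $g$ away from $\fe$, with $h_{g'}(x)=h_g(x)/\N\fe$ whenever $xg$ lies in that class.
\item[(b)] Given $v\mid\infty$, $\zeta\in\PP^1(F_v)$ and $0<\delta\leq1$, there is $g'$, equal to $g$ away from $v$, with $h_{g'}(x)\leq4\delta h_g(x)$ whenever $d_v(xg_v,\zeta)\leq\delta$.
\item[(c)] For $T\geq1$ and $X>0$ we have $\Delta(Q,TX)\ll T\Delta(Q,X)$. Also $\#\{x:h_g(x)\leq X\}\ll1+X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Move the class or the point to $(0:1)$ by some $k\in K$. Then take $g'=gka(z^{-1})$, where $z$ generates $\fe$ in (a) and $|z|_v=\delta$ in (b). For (c), cover one Archimedean $\PP^1(F_v)$ by $O(1/\delta)$ discs as in (b), and recall that at most one point has height less than $1$.
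\end{proof}

Let $\lambda\geq1$ be a parameter. No implied constant below depends on it. Put
\[
D(Q)=\sup_{1\leq M\leq Q}M^{-2}\Delta(M,M^2/\lambda),
\]
with $D(Q)=0$ for $Q<1$. By Lemma \ref{lem:scale}(c),
\begin{equation}\label{eq:D}
\Delta(M,Y)\ll D(Q)(M^2+\lambda Y)\qquad(1\leq M\leq Q,\ Y>0).
\end{equation}

\subsection{The Functional Equation}
\begin{lemma}\label{lem:FE}
If $Q\geq1$ and $X\geq\lambda Q^2$, then $\Delta(Q,X)\ll X^{1+\eps}(1+D(Q))$.
\end{lemma}
\begin{proof}
Fix $g$, write $h=h_g$, and evaluate functions on $\PP$ at $xg_{\fin}$. After a dyadic decomposition it suffices to treat $\Psi=\sum u_\fn$ with $Q/2<\N\fn\leq Q$ and $\|\Psi\|=1$. If some point has $h(x)<1/X$, then it is the only point of height at most $X$ and the bound is trivial. So assume that $h\geq1/X$.

\emph{Step 1: the summation formula.} For a locally constant $u$ on $\PP$, consider the Eisenstein series $E(u,s)=\sum_xu(x)h(x)^{-s}$. Write the completed zeta function at $2s$ as $\gamma(s)\zeta_F(2s)$, and let $\zeta_F^{(\fm)}$ omit the Euler factors at $\fm$. For $u\in U_\fm$,
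\begin{equation}\label{eq:FE}
\gamma(s)\zeta_F^{(\fm)}(2s)E(u,s)=\N\fm^{1-2s}\gamma(1-s)\zeta_F^{(\fm)}(2-2s)E(u,1-s).
\end{equation}
Both sides are entire if $\fm\neq\OO$. If $\fm=\OO$, they have simple poles at $0$ and $1$ with residues independent of $g$.

To see this, use the functional equation for Godement sections. At $\fp^j\,\|\,\fm$ take the Schwartz function equal to $u$ on the primitive vectors of $\OO_\fp^2$ and zero elsewhere. Since $u$ has mean zero on each class modulo $\fp^{j-1}$, this function is $\sum_\zeta u(\zeta)\mathbf 1_{\Lambda_\zeta}$, where $\Lambda_\zeta=\OO_\fp\zeta+\fp^j\OO_\fp^2$. The symplectic Fourier transform of $\mathbf 1_{\Lambda_\zeta}$ is $\N\fp^{-j}\mathbf 1_{\fp^{-j}\Lambda_\zeta}$, up to the usual shift by the different. This produces the factor $\N\fp^{j(1-2s)}$.

Let $\alpha_s$ be multiplicative with $\alpha_s(\fp^j)=\N\fp^{j(2s-1)}(1-\N\fp^{-2s})$ for $j\geq1$. Let $\mathcal M_{s,\fp}$ act in the variable at $\fp$, by $\alpha_s(\fp^j)$ on $U_{\fp^j}$ for $j\geq1$ and by $1-\N\fp^{2s-2}$ on constants. Put
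\[
P_s=\sum_{\fn,\fn'}\prod_{\fp\mid\fn\fn'}(1-\N\fp^{-2s})\,u_\fn\overline{u_{\fn'}},\qquad
P_s^*=\sum_{\fn,\fn'}\Big(\prod_{\fp\mid\fn\fn'}\mathcal M_{s,\fp}\Big)(u_\fn\overline{u_{\fn'}}).
\]
Then $P_{1/2}=P^*_{1/2}$, and \eqref{eq:FE} gives
\[
\zeta_F(2-2s)E(P_{1-s},1-s)=\frac{\gamma(s)}{\gamma(1-s)}\zeta_F(2s)E(P_s^*,s).
\]

Let $\rho\geq0$ be smooth and compactly supported on $[0,\infty)$, equal to $1$ on $[0,1]$, with Mellin transform $\tilde\rho$. Define
\begin{align*}
I(x)&=\frac1{2\pi i}\int_{(2)}\tilde\rho(s)X^sh(x)^{-s}\zeta_F(2s)P_s(x)\,ds,\\
I^*(x)&=\frac1{2\pi i}\int_{(2)}\tilde\rho(1-s)\frac{\gamma(s)}{\gamma(1-s)}X^{1-s}h(x)^{-s}\zeta_F(2s)P^*_s(x)\,ds.
\end{align*}
Expanding the zeta function, we find
\[
I(x)=\sum_\fr\rho\Big(\frac{\N\fr^2h(x)}X\Big)\Big|\sum_{(\fn,\fr)=1}u_\fn(x)\Big|^2\geq|\Psi(x)|^2\mathbf 1_{h(x)\leq X}.
\]
Sum over $x$ and move the contour to $\Re s=-1$. The residues at $0$ and $1$ involve only the means $\langle u_\fn,u_{\fn'}\rangle$, which vanish for $\fn\ne\fn'$. Hence $\sum_xI(x)=\sum_xI^*(x)+O(X)$.

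Put $X_0=X^{\eps-1}Q^4$. Moving the contour far to the right shows that the terms $I^*(x)$ with $h(x)>X_0$ have sum $O(1)$. Therefore
\begin{equation}\label{eq:FEmain}
\sum_{h(x)\leq X}|\Psi(x)|^2\ll X+\Delta(Q,X_0)+\Big|\sum_{h(x)\leq X_0}\big(I^*(x)-I(x)\big)\Big|.
\end{equation}
Here $\Delta(Q,X_0)\ll X^\eps D(Q)Q^2$ by \eqref{eq:D}, which is acceptable.

\emph{Step 2: the polar terms cancel.} In $\Re s>0$ the integrands of $I(x)$ and $I^*(x)$ have a pole only at $s=1/2$, since $1/\gamma(1-s)$ vanishes at $s=1$. The two residues are equal. So in \eqref{eq:FEmain} we may take each integral over any line $\Re s=\sigma\in(0,1/2)$.

For $I$ take $\sigma=\eps$. At each prime dividing both $\fn$ and $\fn'$, write $z=z^2+z(1-z)$ with $z=1-\N\fp^{-2s}$. This expresses $P_s$ as a sum over squarefree $\fb$ of products of two linear combinations of the $u_\fn$ with $\fb\mid\fn$. All coefficients are $O(Q^\eps)$. Thus $I$ contributes $O(X^\eps\Delta(Q,X_0))$.

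\emph{Step 3: the dual sum.} Let $j,j'$ be the exponents of $\fp\mid\fn\fn'$ in $\fn,\fn'$. If $j\neq j'$, then $\mathcal M_{s,\fp}$ acts on $u_\fn\overline{u_{\fn'}}$ by $\alpha_s(\fp^{\max(j,j')})$. If $j=j'$, it acts as a combination of the averages over classes modulo $\fp^i$, $0\leq i\leq j$, with entire coefficients of size $O(\N\fp^{i(2\sigma-1)})$. Write $\mathcal M_{s,\fp}$ as $\alpha_s(\fp^j)\alpha_s(\fp^{j'})$ plus a remainder. The remainder vanishes if $jj'=0$, and otherwise has the same shape and bounds as $\mathcal M_{s,\fp}$. Multiplying out,
\[
P_s^*=\sum_{\fn_0,\fn_0'}\ \sum_{\fe\mid\fgg}c_s(\fn_0,\fn_0',\fe)\,\mathbb E_{\fgg,\fe}\big(\Psi_{\fn_0,s}\overline{\Psi_{\fn_0',\bar s}}\big),\qquad
\Psi_{\fn_0,s}=\sum_{(\fm,\fn_0)=1}\alpha_s(\fm)u_{\fn_0\fm}.
\]
Here $\fn_0=\fgg\fb$ and $\fn_0'=\fgg\fb'$ have the same prime divisors, and $\fgg$ is their part at the primes where the exponents agree. The operator $\mathbb E_{\fgg,\fe}$ averages the variables at the primes of $\fgg$ over their class modulo $\fe$. The coefficient $c_s$ is entire, and $c_s\ll Q^\eps\N(\fe[\fb,\fb'])^{2\sigma-1}$.

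Freeze the variables at $\fn_0$ at a point $\zeta\in\PP^1(\OO/\fn_0)$. Only those $x$ with $xg\equiv\zeta\pmod{\fe\fb}$ then occur, each with weight $\nu(\fe)/\nu(\fgg)$. Applying Lemma \ref{lem:scale}(a) and summing over $\zeta$, we get
\[
\sum_{h(x)\leq Y}\mathbb E_{\fgg,\fe}|\Psi_{\fn_0,s}|^2(x)\leq\nu(\fe\fb)\,\Delta\Big(\frac Q{\N\fn_0},\frac Y{\N(\fe\fb)}\Big)\|\Psi_{\fn_0,s}\|^2.
\]
Put $V=Q^2\N\fe/(\N\fgg^2\,\N(\fb,\fb'))$, so that $1\leq V\leq Q^2$, and $\Sigma(\fn_0)=\sum_{\fn_0\mid\fn}\|u_\fn\|^2$. By \eqref{eq:D} the right-hand side is
\[
\ll Q^\eps D(Q)(V+\lambda Y)(Q/\N\fn_0)^{4\sigma-2}\,\Sigma(\fn_0).
\]
By Cauchy--Schwarz, the term $(\fn_0,\fn_0',\fe)$ and the range $Y/2<h(x)\leq Y$, $Y\le X_0$, contribute
\[
\ll X^{1+\eps}D(Q)\Big(\frac{V^2}{XY}\Big)^\sigma\Big(1+\frac{\lambda Y}V\Big)\sqrt{\Sigma(\fn_0)\Sigma(\fn_0')}.
\]

We may choose $\sigma$ separately for each such term. If $V^2\geq XY$, take $\sigma=\eps$ and use $\lambda Y/V\leq\lambda V/X\leq1$. Otherwise take $\sigma=1/2-\eps$ and use $\lambda\sqrt{Y/X}\leq X^\eps\lambda Q^2/X\leq X^\eps$. In both cases the product of the two brackets is $O(X^\eps)$. Each $\fn_0$ occurs with $O(Q^\eps)$ pairs $(\fn_0',\fe)$, and $\sum_{\fn_0}\Sigma(\fn_0)\ll Q^\eps$. The lemma follows.
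\end{proof}

\subsection{Divisor Switching}
\begin{lemma}\label{lem:switch}
There is $c=c(F)\geq1$ such that $D(Q)\ll Q^\eps(1+D(cQ/\lambda))$ for $Q\geq1$.
\end{lemma}
\begin{proof}
Let $d=[F:\mathbb Q]$, $c=2^{d+2}$ and $D^*=1+D(cQ/\lambda)$. It suffices to show that $\Delta(Q,Q^2/\lambda)\ll Q^{2+\eps}D^*$. Fix $g$. Apart from at most one point, we may restrict to a range $X\leq h_g(x)<2X$ with $1\leq X\leq Q^2/\lambda$. Let $\mathsf K_\fn=(k_\fn(xg,x'g))_{x,x'}$ on this range. These matrices are positive semidefinite, and by duality we must bound $\|\sum_{\N\fn\leq Q}\mathsf K_\fn\|$. Note that $\|\sum a_\fn\mathsf K_\fn\|\leq\max|a_\fn|\,\|\sum\mathsf K_\fn\|$.

Let $\rho\geq0$ be smooth, supported in $[2^{-d-1},2^{d+1}]$ and equal to $1$ on $[2^{-d},2^d]$, with $\rho(t)=\rho(1/t)$. Put
\[
W_\fn(T)=\sum_\fr\frac{\nu(\fn)}{\nu(\fn\fr)}\rho\Big(\frac{\N\fr}T\Big).
\]
The associated Dirichlet series is
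\[
Z_\fn(s)=\sum_\fr\frac{\nu(\fn)}{\nu(\fn\fr)}\N\fr^{-s}=\zeta_F(1+s)\prod_{\fp\nmid\fn}\Big(1-\frac{\N\fp^{-1-s}}{\N\fp+1}\Big).
\]
Hence $W_\fn(T)=c_\fn+R_\fn(T)$, where $c_\fn\asymp1$ is independent of $T$ and
\begin{equation}\label{eq:R}
R_\fn(T)=\frac1{2\pi i}\int_{(-\sigma)}\tilde\rho(s)Z_\fn(s)T^s\,ds\qquad(0<\sigma<1).
\end{equation}
Moreover $0\le W_\fn(T)\ll1$ for all $T$, and $W_\fn(T)\geq W_\OO(T)\gg1$ for $T\geq1$.

Let $x\neq x'$ and $\fa=\fa(x,x')$. The substitution $\fd\mapsto\fa\fd^{-1}$ gives
\[
\sum_{\fd\mid\fa}\rho(\N\fd/Q)=\sum_{\fd\mid\fa}\rho(Q\,\N\fd/\N\fa).
\]
Expand both sides by \eqref{eq:ker}. The right side involves only $\N\fn\leq M_0:=cX/Q$, because $\N\fa\leq2X$. For these $\fn$ the constants $c_\fn$ cancel. So, off the diagonal,
\begin{multline}\label{eq:switch}
\sum_{\N\fn>M_0}\frac{W_\fn(Q/\N\fn)}{\nu(\fn)}\mathsf K_\fn+\sum_{\N\fn\leq M_0}\frac{R_\fn(Q/\N\fn)}{\nu(\fn)}\mathsf K_\fn=\mathsf R,\\
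\mathsf R(x,x')=\mathbf 1_{x\neq x'}\sum_{\N\fn\leq M_0}\frac{\mathsf K_\fn(x,x')}{\nu(\fn)}R_\fn\Big(\frac{\N\fa(x,x')}{Q\,\N\fn}\Big).
\end{multline}
The diagonal entries of the left side are $O(Q)$. The coefficients of the first sum are nonnegative, and are $\gg Q^{-1-\eps}$ for $\N\fn\leq Q$. Those of the second sum are $O(Q^{\eps-1})$ by \eqref{eq:R}. Thus
\begin{equation}\label{eq:switch2}
\Big\|\sum_{\N\fn\leq Q}\mathsf K_\fn\Big\|\ll Q^\eps\big(Q^2+\Delta(M_0,2X)+Q\|\mathsf R\|\big).
\end{equation}
Since $\lambda M_0\leq cQ$, Lemma \ref{lem:FE} gives
\begin{equation}\label{eq:ind}
\Delta(M,Y)\leq\Delta(M,Y+\lambda M^2)\ll Q^\eps D^*(Y+QM)\qquad(M\leq M_0,\ Y\ll Q^2).
\end{equation}
This handles the middle term of \eqref{eq:switch2}.

To bound $\mathsf R$, restrict to $M/2<\N\fn\leq M$, and insert a smooth dyadic partition $d_v\asymp\delta_v$ for each $v\mid\infty$. By \eqref{eq:prod} there are $O(Q^\eps)$ pieces, and on each of them $\N\fa\asymp Y:=X\prod_v\delta_v\gg1$. Cut $\prod_{v\mid\infty}\PP^1(F_v)$ into cells of $d_v$-diameter $\asymp\delta_v$. The piece becomes a block matrix with $O(1)$ nonzero blocks in each row and column.

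Insert \eqref{eq:R} and \eqref{eq:prod}. The powers of $h_g(x)$ and $h_g(x')$ are already separated. On a pair of cells, $(d_v/\delta_v)^s$ times the dyadic cutoff is smooth in rescaled coordinates, with derivatives polynomially bounded in $s$. A Fourier expansion therefore separates $x$ from $x'$ at the cost $(1+|s|)^{O(1)}$. By Lemma \ref{lem:scale}(b), the points in two neighboring cells have height $O(Y)$ for some $g'$ with $g'_{\fin}=g_{\fin}$. So the piece has norm
\[
\ll M^{-1}(QM/Y)^\sigma\Delta(M,O(Y)).
\]
Take $\sigma=\eps$ if $Y\leq QM$ and $\sigma=1-\eps$ otherwise. Then \eqref{eq:ind} gives $\|\mathsf R\|\ll Q^{1+\eps}D^*$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:P1}]
Let $0<\eta<1$ and $\lambda=cQ^\eta$. Apply Lemma \ref{lem:switch} at most $1+1/\eta$ times, with $\eps=\eta^2$. This gives $D(Q)\ll_\eta Q^{2\eta}$. Now use \eqref{eq:D}.
\end{proof}

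\section{Moment Estimates over Varying Levels}\label{sec4}

Let $\mathcal F(Q,T)$ be the set of cuspidal representations $\sigma$ of $\mathrm{PGL}_2/F$ whose conductor ideal has norm at most $Q$ and with $C(\sigma_\infty)\leq T$.

\begin{prop}\label{prop:LS}
For $Q,T,X\geq1$ and complex numbers $a_\fm$,
\[
\sum_{\sigma\in\mathcal F(Q,T)}\Big|\sum_{\N\fm\leq X}a_\fm\lambda_\sigma(\fm)\Big|^2\ll T^{O(1)}Q^\eps(Q^2+X)\sum_\fm|a_\fm|^2.
\]
\end{prop}
\begin{proof}
We prove the dual inequality. Let $\varphi=\sum_\sigma b_\sigma\varphi_\sigma$, a combination of standard vectors. By Parseval's identity on $F\backslash\A$, for a suitable constant $c$,
\[
\sum_{\N\fm\leq X}\Big|\sum_\sigma b_\sigma\lambda_\sigma(\fm)\Big|^2\ll\int_{\substack{F^\times\backslash\A^\times\\|y|\geq1/(cX)}}\int_{F\backslash\A}|\varphi(n(x)a(y))|^2\,dx\,\frac{d^\times y}{|y|}.
\]
By the Sobolev inequality on $K_\infty$, we may replace $|\varphi(b)|^2$ by a finite sum of terms $\int_{K_\infty}|\mathcal D\varphi(bk)|^2dk$.

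Let $x_0=(0:1)$. For $g\in G(\A)$ define a function $u_g$ on $\PP$ by
\[
u_g(x_0k^{-1})=\mathcal D\varphi(gk),\qquad k\in K_{\fin}.
\]
A new vector of conductor $\fn$ is fixed by $K_0(\fn)$, and its average over $K_0(\fn\fp^{-1})$ vanishes for $\fp\mid\fn$. Hence $u_g\in\bigoplus_{\N\fn\leq Q}U_\fn$. Also $u_{\gamma g}=u_g$ for $\gamma\in G(F)$. If $g=bk$ with $b=n(x)a(y)$, then $u_g(x_0g_{\fin})=\mathcal D\varphi(bk_\infty)$ and $h_g(x_0)=|y|^{-1}$. By the Iwasawa decomposition, our integral is a constant multiple of
\[
\int_{Z(\A)B(F)\backslash G(\A)}\mathbf 1_{h_g(x_0)\leq cX}|u_g(x_0g_{\fin})|^2dg=\int_{[\overline G]}\sum_{h_g(x)\leq cX}|u_g(xg_{\fin})|^2dg.
\]
This is at most $\Delta(Q,cX)\|\mathcal D\varphi\|^2$. The vectors $\mathcal D\varphi_\sigma$ are orthogonal, so Theorem \ref{thm:P1} and \eqref{eq:sob} finish the proof.
\end{proof}

\begin{prop}\label{prop:mom}
Let $\xi$ be a unitary Hecke character and $t\in\mathbb R$. With sums over $\sigma\in\mathcal F(Q,T)$,
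\begin{align}
\sum_\sigma|L(1/2,\sigma\otimes\xi)|^2&\ll T^{O(1)}(QC(\xi))^\eps\big(Q^2+Q^{\frac12}C(\xi)\big),\label{eq:M1}\\
\sum_\sigma|L(1/2,\sigma\times\Ad\pi')|^2&\ll(TC(\pi'))^{O(1)}Q^{2+\eps},\label{eq:M2}\\
\sum_\sigma|L(1/2+it,\sigma)|^6&\ll(T(1+|t|))^{O(1)}Q^{2+\eps}.\label{eq:M3}
\end{align}
\end{prop}
\begin{proof}
Let $\Pi$ be $\xi$, $\Ad\pi'$, or the isobaric sum of three copies of $|\cdot|^{it}$, and let $n\in\{1,3\}$ be its degree. The function $L(s,\sigma\times\Pi)$ is entire, because a constituent of $\Ad\pi'$ of degree two has nontrivial quadratic central character. Its conductor is $O(Y)$, where $Y=(QT)^nC(\Pi)^2$.

Write
\[
L(s,\sigma\times\Pi)=H_\sigma(s)\sideset{}{^\flat}\sum_\fm\lambda_\sigma(\fm)\lambda_\Pi(\fm)\N\fm^{-s},
\]
where $\flat$ restricts to squarefree ideals with no prime factor below a large constant. Replace the Dirichlet coefficients of $H_\sigma$ by their absolute values and let $\Re s\geq1/2+\eps$. Since $3\vartheta<1/2$, the Euler factors are then $O(1)$ at small or ramified primes, and
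\[
1+O\big((\alpha_\sigma(\fp)^6+\alpha_{\pi'}(\fp)^6)\N\fp^{-1-2\eps}\big)
\]
at the others. The term with $\pi'$ occurs only for $\Pi=\Ad\pi'$. By \eqref{eq:six} the product is $O(Y^\eps)$, with an extra factor $C(\pi')^\eps$ in that case.

The approximate functional equation \cite[\S5.2]{IK04} bounds $|L(1/2,\sigma\times\Pi)|$ by
\[
\Big|\int_{(2)}L(1/2+s,\sigma\times\Pi)\,\mathcal G_\sigma(s)\frac{ds}s\Big|,
\]
where $\mathcal G_\sigma$ is holomorphic in $\Re s>0$ and $\mathcal G_\sigma(s)\ll_{\Re s}Y^{\Re s/2}e^{-|s|}$. Moving the contour to the right, we see that the terms with $\N\fm>Y^{1/2+\eps}$ contribute $O(1)$. For the others move to $\Re s=\eps$ and bound $H_\sigma$ as above. Apply Cauchy--Schwarz to the integral, and then Proposition \ref{prop:LS} and \eqref{eq:six}. The large sieve constant is $T^{O(1)}Y^\eps(Q^2+Q^{n/2}C(\Pi))$, and all three bounds follow.
\end{proof}

\section{Choice of Test Vectors}\label{sec5}

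From now on $C=C(\pi)$ and $C'=C(\pi')$. Let $\fc'$ be the conductor ideal and $\omega'$ the central character of $\pi'$, and put $\chi=(\omega\omega')^{-1}$. Let $S$ consist of the Archimedean places and those at which $\pi$, $\pi'$ or $\psi$ ramifies. Let $\varphi\in\pi$ and $\phi\in\pi'$ be the standard vectors relative to $\psi$ and $\overline\psi$. These vectors, and the section below, are essentially those of \cite[\S3.6]{MV10}.

\subsection{The Section}
Put $Q_v=\max\{C(\pi_v),C(\pi_v')\}$ for finite $v\in S$, and $Q_v=A_1C(\pi_v)C(\pi'_v)^{A_1}$ for $v\mid\infty$, where $A_1$ is a large absolute constant. Thus
\[
C\ll\prod_{v\in S}Q_v\ll C\,C'^{O(1)}.
\]
Choose $z_v\in F_v^\times$ with $|z_v|=Q_v^{-1}$. Let $\beta_v=\mathbf 1_{\OO_v}$ for $v<\infty$. For $v\mid\infty$ let $\beta_v\geq0$ be a fixed nonzero smooth function supported in the unit ball.

Define $f_s=\prod_vf_{s,v}$ by
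\[
f_s\big(n(x)\diag(a,d)g\big)=|a/d|^s\chi(d)f_s(g)
\]
and the following conditions. For $v\notin S$, $f_{s,v}=1$ on $K_v$. For $v\in S$, $f_{s,v}$ is supported on $B(F_v)\bar n(F_v)$ and
\[
f_{s,v}(\bar n(c))=Q_v^{1/2}\beta_v(c/z_v).
\]
Then $\int_K|f_{1/2+it}|^2\ll1$. We can write $f_s=f_{1/2}H^{s-1/2}$, where $H\asymp\hgt$ on the support of $f_{1/2}$. Let $E(f_s)$ be the Eisenstein series of $f_s$. We denote local Rankin--Selberg integrals by
\[
\Psi_v(W,W',f)=\int_{Z(F_v)N(F_v)\backslash G(F_v)}W(g)W'(g)f(g)\,dg.
\]
In the coordinates $g=a(y)\bar n(c)$, the measure is $|y|^{-1}d^\times y\,dc$ times a constant $\asymp1$.

\begin{lemma}\label{lem:lower}
For fixed real $s\in(1/2,3/4]$,
\[
L(s,\pi\times\pi')\ll C'^{O(1)}C^{\frac12+\eps}\Big|\int_{[\overline G]}\varphi\,\phi\,E(f_s)\Big|.
\]
\end{lemma}
\begin{proof}
Up to a constant, the period is
\[
\frac{L^S(s,\pi\times\pi')}{L^S(2s,\overline\chi)}\prod_{v\in S}\Psi_v(W_v,W_v',f_{s,v}).
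\]
The Euler factors of $L(s,\pi\times\pi')$ in $S$ are bounded, so it suffices to show $|\Psi_v|\gg Q_v^{-1/2}$. We have $|\Psi_v|\asymp Q_v^{-1/2}|\int\beta_v(c)\mathcal I(z_vc)\,dc|$, where
\[
\mathcal I(u)=\int_{F_v^\times}W_v(a(y)\bar n(u))W_v'(a(y)\bar n(u))|y|^{s-1}d^\times y.
\]
If $v$ is finite, both vectors are fixed by $\bar n(z_v\OO_v)$. The series $\sum_j\lambda_\pi(\fp^j)\lambda_{\pi'}(\fp^j)\N\fp^{-js}$ is a quotient of Euler factors of modulus $\asymp1$, so $|\mathcal I(0)|\asymp1$.

Let $v\mid\infty$. Then $\mathcal I(0)=\int\beta_{0,v}^2|y|^{s-1}d^\times y\gg1$. Let $r\leq Q_v^{-1/[F_v:\mathbb R]}$ be the ordinary modulus of $u=z_vc$. By \eqref{eq:kir} and unitarity,
\[
\|\bar n(u)W_v-W_v\|\ll r\,C(\pi_v)^{1/[F_v:\mathbb R]}.
\]
Taylor's formula to a fixed order $m$ gives $\bar n(u)W_v'=W_v'+W_1+W_2$. Here $W_1$ has Kirillov function supported in the support of $\beta_{0,v}$, and
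\[
\|W_1\|\ll rC(\pi_v')^{O(m)},\qquad\mathcal S(W_2)\ll r^mC(\pi_v')^{O(m)}.
\]
Use Cauchy--Schwarz for the terms with $W_v'$ and $W_1$, and \eqref{eq:whit} for the term with $W_2$. This gives
\[
\mathcal I(u)-\mathcal I(0)\ll rC(\pi_v)^{1/[F_v:\mathbb R]}+\big(r+r^mC(\pi_v)^{O(1)}\big)C(\pi_v')^{O(m)}.
\]
If first $m$ and then $A_1$ are large enough, then $|\mathcal I(u)-\mathcal I(0)|\leq\mathcal I(0)/2$.
\end{proof}

\subsection{Incomplete Eisenstein Series}
We localize in the height, so that no regularization will be needed. In $\Re s\geq1/2$, $E(f_s)$ has at most one pole. It is simple and lies at a point $s_*$ with $\Re s_*=1$. If there is no pole, put $s_*=1$. Fix a nonzero $V_0\in C_c^\infty(0,\infty)$ with $V_0\geq0$, and let $V(u)=V_0(u)-2^{1/2-s_*}V_0(2u)$. Then
\[
\widehat V(s):=\int_0^\infty V(u)u^{\frac12-s}d^\times u=(1-2^{s-s_*})\widehat V_0(s).
\]
For $y>0$ define
\[
E_y(g)=\sum_{\gamma\in B(F)\backslash G(F)}f_{1/2}(\gamma g)V\Big(\frac{H(\gamma g)}y\Big),\qquad P(y)=\int_{[\overline G]}\varphi\,\phi\,E_y.
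\]
Since $\widehat V(s_*)=0$, Mellin inversion gives
\begin{equation}\label{eq:wave}
E_y=\frac1{2\pi}\int_{\mathbb R}\widehat V(1/2+it)y^{-it}E(f_{1/2+it})\,dt.
\end{equation}
Thus $E_y$ lies in the continuous spectrum. The Plancherel formula \cite{GJ79} and Lemma \ref{lem:scale}(c) give
\begin{equation}\label{eq:Enorm}
\|E_y\|_2\ll1,\qquad\|E_y\|_\infty\ll\big(CC'(y+y^{-1})\big)^{O(1)}.
\end{equation}
So $P(y)$ is bounded, and it decays rapidly as $y\to\infty$. By analytic continuation from $\Re s>1$,
\begin{equation}\label{eq:mellin}
\widehat V(s)\int_{[\overline G]}\varphi\,\phi\,E(f_s)=\int_0^\infty P(y)y^{s-\frac12}d^\times y\qquad(\Re s>1/2).
\end{equation}

\section{Local Integrals on the Dual Side}\label{sec6}

In this section $\sigma_v$ is a local component of a cuspidal representation of $\mathrm{PGL}_2/F$, and $W$ lies in its Whittaker model. Let $s_j=1/2+it_j$ and $f_j=f_{s_j,v}$ for $j=1,2$. Let $W_1(g)=\int f_1(wn(x)g)\psi_v(x)\,dx$ be the Jacquet integral of $f_1$.

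\begin{lemma}\label{lem:S}
For $v\in S$ we have
\[
\Psi_v(W,W_1,\overline{f_2})\ll\mathcal S(W)\,Q_v^{\vartheta-\frac12+\eps}C(\chi_v)^{-\vartheta},
\]
with an extra factor $(1+|t_1|)^{O(1)}$ if $v\mid\infty$.
\end{lemma}
\begin{proof}
Drop the index $v$. From
$wn(x)a(y)=\left(\begin{smallmatrix}y/x&-1\\&x\end{smallmatrix}\right)\bar n(y/x)$
we get
\[
W_1(a(zy)\bar n(zc))=|z|^{it_1}|y|^{s_1}J(y,c),\qquad J(y,c)=\int\frac{\chi(x)}{|x|^{1+2it_1}}\beta\Big(c+\frac yx\Big)\psi(x)\,dx.
\]
The integral is a Fourier transform in the sense of distributions.

Let $\tau\in\{1/4,1/2\}$ and $\beta(c)\neq0$. Expand $u\mapsto\beta(c+u)$ by Mellin inversion in characters $\xi$ of $F_v^\times$ with $|\xi|=|\cdot|^{-\tau}$. The coefficients decay rapidly in $C(\xi)$, uniformly in $c$. At finite places they are bounded and only unramified $\xi$ occur. By Tate's local functional equation, the $x$-integral attached to $\xi$ is $\xi(y)$ times a gamma factor of size $O(C(\chi\xi^{-1}|\cdot|^{-2it_1})^{\tau-1/2})$. Therefore, up to the stated power of $1+|t_1|$,
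\[
J(y,c)\ll\min\{C(\chi)^{-\frac14}|y|^{-\frac14},|y|^{-\frac12}\}.
\]
Rescaling both coordinates by $z$ and using \eqref{eq:whit}, we obtain
\[
\Psi_v\ll\mathcal S(W)\iint|zy|^{\frac12-\vartheta-\eps}|J(y,c)|\beta(c)\,d^\times y\,dc.
\]
Split the $y$-integral at $|y|=C(\chi)$ to conclude.
\end{proof}

\begin{lemma}\label{lem:p}
Let $v=\fp\notin S$ have large norm $q$, and let $W$ be a unit vector fixed by the Iwahori subgroup $I$.
\begin{enumerate}
\item[(a)] Both $\Psi_v(W,t_\fp W_1,\overline{f_2})$ and $\Psi_v(W,W_1,t_\fp\overline{f_2})$ are $O(q^{-1/2})$.
\item[(b)] Suppose that $\sigma_v$ is special. Let $\phi_v\in\pi_v'$ be a spherical unit vector, and give $K_v$ volume $1$. Then
\[
\int_{\mathrm{PGL}_2(F_v)}\big|\langle gW,W\rangle\langle g\phi_v,\phi_v\rangle\langle gt_\fp\phi_v,t_\fp\phi_v\rangle\big|\,dg\ll q^{-1}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The element $\left(\begin{smallmatrix}&1\\\varpi&\end{smallmatrix}\right)$ normalizes $I$. Up to scalars of modulus one, it exchanges a spherical vector with its translate by $t_\fp$. So it suffices to treat the first integral.

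Suppose that $\sigma_v$ is unramified, with spherical unit vector $W^\circ$. By \eqref{eq:hecke}, $W$ is a combination of $W^\circ$ and $t_\fp W^\circ$ with bounded coefficients. By invariance,
\begin{align*}
\Psi_v(W^\circ,t_\fp W_1,\overline{f_2})&=\Psi_v(W^\circ,e_\fp t_\fp W_1,\overline{f_2}),\\
\Psi_v(t_\fp W^\circ,t_\fp W_1,\overline{f_2})&=\Psi_v(W^\circ,W_1,e_\fp t_\fp^{-1}\overline{f_2}).
\end{align*}
The sections $f_j$ lie in tempered representations, so both are $O(q^{-1/2})$ by \eqref{eq:hecke}.

Suppose that $\sigma_v$ is special. Then $|W(a(y))|\asymp|y|\mathbf 1_{\OO_v}(y)$, and $W_1(a(y))\ll|y|^{1/2-\eps}\mathbf 1_{\OO_v}(y)$. Also
\[
|W(a(y)w)|=|W(a(\varpi y))|,\qquad|t_\fp W_1(a(y)w)|=|W_1(a(\varpi y))|.
\]
Use the Iwasawa decomposition and $K_v=I\sqcup N(\OO_v)wI$. The first cell has volume $1/(q+1)$ and contributes $O(q^{-3/2})$. The second contributes
\[
\ll\int|W(a(\varpi y))W_1(a(\varpi y))|\,|y|^{-1/2}d^\times y\ll q^{-1/2}.
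\]

(b) For each $l\geq0$ there are at most four Iwahori double cosets of length $l$. Each has volume $q^l/(q+1)$. On it, $|\langle gW,W\rangle|=q^{-l}$, the spherical coefficient is $O((l+1)q^{(\vartheta-1/2)\max(l-1,0)})$, and the third coefficient is at most $1$. Sum over $l$.
\end{proof}

\section{Bounds for the Amplified Period}\label{sec7}

Let $L$ be large in terms of $\eps$. Let $\mathcal P$ be the set of primes $\fp\notin S$ with $L<\N\fp\leq2L$. Put
\[
\mathcal A=\sum_{\fp\in\mathcal P}|\lambda_\pi(\fp)|,\qquad\kappa=C^{\vartheta-\frac12}C(\omega)^{-\vartheta},\qquad\mathcal R=L^{1+2\vartheta}+\kappa\big(L^3+L^{\frac32}C(\omega)^{\frac12}\big).
\]
Fix $y>0$, and write $E=E_y$ and $\mathcal C=CC'L(y+y^{-1})$. In this section $U\lesssim U'$ means $U\ll C'^{O(1)}\mathcal C^\eps U'$. Note that $C(\chi)\lesssim C(\omega)\lesssim C(\chi)$.

\begin{prop}\label{prop:amp}
We have $|P(y)|^2\mathcal A^2\lesssim\mathcal R$.
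\end{prop}

The proof occupies the rest of the section.

\subsection{Amplification}
Let $\Theta=\phi E$ and $\Theta_\fp=\N\fp^{1/2}e_\fp t_\fp\Theta$. By \eqref{eq:hecke}, $|\int\varphi\,\Theta_\fp|\asymp|\lambda_\pi(\fp)P(y)|$. Sum over $\fp$ with suitable phases and apply Cauchy--Schwarz:
\[
|P(y)|^2\mathcal A^2\lesssim\sum_{\fp_1,\fp_2\in\mathcal P}|\langle\Theta_{\fp_1},\Theta_{\fp_2}\rangle|.
\]
Since $E$ is orthogonal to cusp forms, $\Theta$ is orthogonal to all characters of $G(\A)$. So \eqref{eq:hecke}, \eqref{eq:sob} and \eqref{eq:Enorm} give $\|\Theta_\fp\|\ll L^\vartheta\|\Theta\|\lesssim L^\vartheta$.

For $\fp_1\neq\fp_2$, abbreviate $t_{\fp_i},e_{\fp_i},e'_{\fp_i}$ to $\mathsf t_i,e_i,e_i'$, and put
\[
\Phi=\mathsf t_1\phi\cdot\overline{\mathsf t_2\phi},\qquad\mathcal E=\mathsf t_1E\cdot\overline{\mathsf t_2E}.
\]
Each $\mathsf t_i\Theta$ is spherical at the other prime, so $\langle\Theta_{\fp_1},\Theta_{\fp_2}\rangle=\N(\fp_1\fp_2)^{1/2}\int\Phi\mathcal E$. Hence
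\begin{equation}\label{eq:amp}
|P(y)|^2\mathcal A^2\lesssim L^{1+2\vartheta}+L\sum_{\fp_1\neq\fp_2}\Big|\int_{[\overline G]}\Phi\,\mathcal E\Big|.
\end{equation}

\subsection{The Part that is Old at Both Primes}
The function $\Phi$ lives on $\mathcal Y=[\overline G]/K_0(\fc'\fp_1\fp_2)$. Let $\Pi_i$ be the orthogonal projection of $L^2(\mathcal Y)$ onto the sum of the images of $e_i$ and $e_i'$. It is the identity on constituents unramified at $\fp_i$, and zero on those that are special at $\fp_i$. The whole non-cuspidal spectrum of $\mathcal Y$ is unramified at both primes.

\begin{lemma}\label{lem:old}
We have
\[
\|\Pi_i\Phi\|_2\lesssim|\lambda_{\pi'}(\fp_i)|L^{-\frac12},\qquad\int_{[\overline G]}(\Pi_1\Pi_2\Phi)\,\mathcal E\lesssim L^{2\vartheta-2}.
\]
\end{lemma}
\begin{proof}
Let $\Pi_0$ be the projection onto the characters in $L^2(\mathcal Y)$. These come from quadratic characters unramified at all finite places, so there are $O(1)$ of them. Put $p=e_i-\Pi_0$ and $p'=e_i'-\Pi_0$. By \eqref{eq:hecke}, $pp'$ and $p'p$ have norm $O(L^{\vartheta-1/2})$ on $L^2(\mathcal Y)$. They have norm $O(1)$ on $L^\infty(\mathcal Y)$. Fix $r\in[2,\infty)$. By Riesz--Thorin, their norms on $L^r(\mathcal Y)$ are at most $1/2$ for large $L$.

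The formula for the projection onto a sum of two subspaces,
\[
\Pi_i=\Pi_0+p+p'-pp'-p'p+pp'p+p'pp'-\cdots,
\]
therefore converges on $L^r(\mathcal Y)$. Grouping words by their first and last letters, we get
\begin{equation}\label{eq:proj}
\Pi_i=\sum_{a,b\in\{e_i,e_i'\}}a\,T_{a,b}\,b.
\end{equation}
The operators $T_{a,b}$ have norm $O(1)$ on $L^r(\mathcal Y)$, and they commute with the operators at the other prime.

Now
\[
e_1\Phi=(e_1\mathsf t_1\phi)\,\overline{\mathsf t_2\phi},\qquad e_1'\Phi=\mathsf t_1\big(\phi\cdot\overline{\mathsf t_2e_1\mathsf t_1^{-1}\phi}\big),
\]
and similarly at $\fp_2$. With \eqref{eq:hecke} and $r=2$, this gives the first claim. For $b_i\in\{e_i,e_i'\}$ it also gives $\|b_1b_2\Phi\|_\infty\lesssim L^{2\vartheta-1}$.

The same identities hold for $\mathcal E$. Since $E$ lies in the continuous spectrum, each $e_i\mathsf t_i^{\pm1}$ reduces the $L^2$-norm by a factor $O(L^{-1/2})$. Thus $\|a_1a_2\mathcal E\|_1\ll L^{-1}$ for $a_i\in\{e_i,e_i'\}$, while $\|a_1a_2\mathcal E\|_\infty\ll\mathcal C^{O(1)}$. Interpolating, $\|a_1a_2\mathcal E\|_{r/(r-1)}\ll L^{-1}\mathcal C^{O(1/r)}$. The second claim follows from \eqref{eq:proj} and H\"older's inequality with $r$ large.
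\end{proof}

So $\Pi_1\Pi_2\Phi$ contributes $\lesssim L^{1+2\vartheta}$ to \eqref{eq:amp}.

\subsection{The Cuspidal Periods}
The function $(1-\Pi_1\Pi_2)\Phi$ is cuspidal. Expand it in an orthonormal basis of $K_\infty$-isotypic pure tensors $u\in\sigma$ on $\mathcal Y$. Here $\sigma$ is special at one or both of $\fp_1,\fp_2$.

Each $u$ is an eigenvector of the elliptic Laplacian of $\mathrm{PGL}_2(F_\infty)$. By \eqref{eq:sob}, the $j$-th power of this operator applied to $\Phi$ has norm $O_j(C'^{O(j+1)})$. In view of \eqref{eq:Enorm}, we may discard the eigenvalues larger than $C'^{O(1)}\mathcal C^\eps$ with an error $O(\mathcal C^{-10})$. For the remaining $u$, the following are all $\lesssim1$: the conductor $C(\sigma_\infty)$, the number of $u$ in each $\sigma$, and the product of the normalized Sobolev norms of $u$ over $v\in S$.

With a large constant $A_2=A_2(F)$, put
\[
\mathcal L(\sigma)=\iint_{\mathbb R^2}\frac{|L(1/2+it,\sigma)L(1/2+it',\sigma\otimes\chi)|}{(1+|t|+|t'|)^{A_2}}\,dt\,dt'.
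\]

\begin{lemma}\label{lem:global}
For each remaining $u\in\sigma$,
\begin{equation}\label{eq:uE}
\int_{[\overline G]}u\,\mathcal E\lesssim\kappa L^{-1}\mathcal L(\sigma).
\end{equation}
If $\sigma$ is special at both primes, then also
\begin{equation}\label{eq:uPhi}
\langle\Phi,u\rangle\lesssim L^{-1}|L(1/2,\sigma\times\Ad\pi')L(1/2,\sigma)|^{\frac12}.
\end{equation}
\end{lemma}
\begin{proof}
Insert \eqref{eq:wave} for both factors of $\mathcal E$, with parameters $t_1,t_2$, and unfold the second Eisenstein series. Let $S'=S\cup\{\fp_1,\fp_2\}$. The integrand is, up to a constant and the rapidly decaying weights from \eqref{eq:wave},
\[
\frac{L^{S'}(\frac12+i(t_1-t_2),\sigma)\,L^{S'}(\frac12-i(t_1+t_2),\sigma\otimes\chi)}{L^{S'}(1+2it_1,\overline\chi)\,L^{S'}(1-2it_2,\chi)}\prod_{v\in S'}\Psi_v.
\]
By \eqref{eq:edge}, the denominator and the normalization of the Whittaker function of $u$ cost only $\eps$-powers. By Lemma \ref{lem:S}, the places in $S$ give $\kappa$. By Lemma \ref{lem:p}(a), the two primes give $L^{-1}$. This proves \eqref{eq:uE}.

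Ichino's formula \cite{Ich08} expresses $|\langle\Phi,u\rangle|^2/\|\phi\|^4$ as a constant times
\[
\frac{L(1/2,\sigma\times\Ad\pi')L(1/2,\sigma)}{L(1,\Ad\pi')^2L(1,\Ad\sigma)}
\]
times a product of local factors. At the Archimedean places and those dividing $\fc'\fp_1\fp_2$, these are, up to bounded factors, the integrals of the product of the three normalized matrix coefficients. The other places contribute $O(1)$. As $3\vartheta<1/2$, the integrals at $\fc'$ and at infinity are $\lesssim1$ by the decay of matrix coefficients \cite[\S2.5]{MV10}. Lemma \ref{lem:p}(b) and \eqref{eq:edge} now give \eqref{eq:uPhi}.
\end{proof}

\subsection{Summation over the Amplifier}
Consider first those $\sigma$ that are special at both primes. Such a $\sigma$ determines the set $\{\fp_1,\fp_2\}$, and it lies in $\mathcal F(4L^2\N\fc',T)$ for some $T\lesssim1$. By Lemma \ref{lem:global}, these $\sigma$ contribute to \eqref{eq:amp}
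\[
\lesssim\kappa L^{-1}\sum_{\sigma\in\mathcal F(4L^2\N\fc',T)}|L(1/2,\sigma\times\Ad\pi')|^{\frac12}|L(1/2,\sigma)|^{\frac12}\mathcal L(\sigma).
\]
Under the integral defining $\mathcal L(\sigma)$, apply H\"older's inequality to the four $L$-values with exponents $4,12,6,2$. By Proposition \ref{prop:mom} the result is
\[
\lesssim\kappa L^{-1}\cdot L^2\cdot\big(L^4+LC(\omega)\big)^{\frac12}\ll\mathcal R.
\]

Next let $\sigma$ be unramified at $\fp_1$ and special at $\fp_2$; the remaining case is symmetric. By Cauchy--Schwarz over $u$, Lemma \ref{lem:old} and \eqref{eq:uE}, the contribution is
\[
\lesssim\kappa L^{-\frac12}\sum_{\fp_1}|\lambda_{\pi'}(\fp_1)|\sum_{\fp_2}\Big(\sum_{\sigma}\mathcal L(\sigma)^2\Big)^{\frac12}
\lesssim\kappa L\Big(\sum_{\sigma\in\mathcal F(2L\N\fc',T)}\mathcal L(\sigma)^2\Big)^{\frac12}.
\]
In the second step we used \eqref{eq:six}, and the fact that $\sigma$ determines $\fp_2$. Bound $L(1/2+it,\sigma)$ by convexity and apply \eqref{eq:M1}. This gives
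\[
\lesssim\kappa L\cdot L^{\frac14}\big(L^2+L^{\frac12}C(\omega)\big)^{\frac12}\ll\mathcal R.
\]
The proof of Proposition \ref{prop:amp} is complete. \qed

\section{Proofs of the Main Results}\label{sec8}

\subsection{Proof of Theorem \ref{B}}
For bounded $L$ the theorem follows from convexity. The primes in $S$ contribute $O(L^\vartheta\log(3CC'))$ to the sum over $\fp$, and convexity covers them as well. So we may assume that $L$ is large and replace that sum by $\mathcal A$.

Fix a small $\delta>0$. Since $|\widehat V(1/2+\delta)|\gg1$, Lemma \ref{lem:lower} and \eqref{eq:mellin} give
\[
L(1/2+\delta,\pi\times\pi')\ll C'^{O(1)}C^{\frac12+\eps}\int_0^\infty|P(y)|y^\delta\,d^\times y.
\]
For $y\leq C$ apply Proposition \ref{prop:amp} with $\eps<\delta$, so that the integral converges at $0$. For $y>C$, \eqref{eq:sob} and \eqref{eq:Enorm} give $P(y)\ll C'^{O(1)}C^\eps y^{-1}$. This is more than enough, since $\mathcal A\ll L^{1+\vartheta}$ and $\mathcal R\gg C^{-1/2}L^3$.

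Apply this with $\pi'\otimes|\cdot|^{it}$ in place of $\pi'$:
\[
\mathcal A\,|L(1/2+\delta+it,\pi\times\pi')|\ll_\delta\big(C'(1+|t|)\big)^{O(1)}(CL)^{O(\delta)}(C\mathcal R)^{\frac12}.
\]
By the functional equation, a bound of the same shape holds on $\Re s=1/2-\delta$. The Phragm\'en--Lindel\"of principle gives it at $s=1/2$. As $\delta$ is arbitrary, Theorem \ref{B} follows. \qed

\subsection{Hecke Eigenvalues at Primes}
\begin{lemma}\label{lem:primes}
Let $0<\eta<1/10$. There is $R=R(F,\eta)$ with the following property. Suppose that $\pi$ is not $R$-exceptional and that $C$ is large in terms of $\eta$. Then for every $a\in[1/5,1/2]$ there is $L\in[C^{a-\eta},C^a]$ with
\[
\sum_{L<\N\fp\leq2L}|\lambda_\pi(\fp)|\gg_{\eta,\eps} LC^{-\eps}.
\]
\end{lemma}
\begin{proof}
Put $\ell=\log C$ and $\mathcal Z(s)=L(s,\pi\times\widetilde\pi)=\zeta_F(s)L(s,\Ad\pi)$. Write $-\mathcal Z'/\mathcal Z(s)=\sum_\fn\Lambda(\fn)\N\fn^{-s}$. Then $\Lambda\geq0$, and $\Lambda(\fp)=|\lambda_\pi(\fp)|^2\log\N\fp$ at unramified primes.

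Let $\rho$ run over the nontrivial zeros of $\mathcal Z$. The Hadamard product and $\Lambda\geq0$ give
\[
\sum_\rho\Re\frac1{1+r-\rho}\leq\frac1r+O(\ell)\qquad(0<r\leq1).
\]
So there are $O(1+r\ell)$ zeros with $|\rho-1|\leq r\leq1$. Together with the standard count for $r\geq1$, this shows that for all $U\geq1$ there are $O(U^2)$ zeros with $|\rho-1|\leq U/\ell$. For large $C$, the hypothesis leaves no zero with $|\rho-1|\leq R/(2\ell)$.

Let $g\geq0$ be a translate of a fixed smooth function, supported in $(a-\eta,a)$, with integral $1$. Put $\hat g(z)=\int g(u)e^{uz}du$. Then $\hat g(z)\ll_\eta(1+|z|)^{-3}$ for $\Re z\leq0$. The explicit formula \cite[\S5.5]{IK04} gives, as $C\to\infty$,
\[
\frac1\ell\sum_\fn\frac{\Lambda(\fn)}{\N\fn}g\Big(\frac{\log\N\fn}\ell\Big)=1-\sum_\rho\hat g((\rho-1)\ell)+o(1)=1+O_\eta(R^{-1})+o(1).
\]
Ramified primes and higher prime powers contribute $o(1)$, because $2\vartheta<1/2$. So for large $R$, some $L\in[C^{a-\eta},C^a]$ satisfies
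\[
\sum_{L<\N\fp\leq2L}|\lambda_\pi(\fp)|^2\gg_\eta L/\log L.
\]
By \eqref{eq:six}, the corresponding sum of fourth powers is $O(LC^\eps)$. H\"older's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
For bounded $C$ use convexity. Otherwise put $L_0=C^{\frac13-\vartheta}C(\omega)^\vartheta$. Since $1\ll C(\omega)\ll C$, we have $C^{1/5}\leq L_0\leq C^{1/2}$. Lemma \ref{lem:primes} with $C^a=L_0$ supplies a value of $L$, and Theorem \ref{B} gives
\[
|L(1/2,\pi\times\pi')|^2\ll_\eta C'^{O(1)}C^{1+O(\eta)}\big(L_0^{2\vartheta-1}+\kappa L_0+\kappa C(\omega)^{\frac12}L_0^{-\frac12}\big).
\]
Each term in the bracket is $O(C^{-1/6})$. Indeed,
\[
\kappa L_0=C^{-\frac16},\qquad\kappa C(\omega)^{\frac12}L_0^{-\frac12}=C^{-\frac16}\Big(\frac{C(\omega)}C\Big)^{\frac{1-3\vartheta}2},
\]
and $(1-2\vartheta)(\frac13-\vartheta)=\frac{1075}{6144}>\frac16$. Taking $\eta$ small in terms of $\eps$, we obtain \eqref{eq:main}. \qed

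\subsection{Proofs of Corollaries \ref{C} and \ref{D}}
Let $N_\Pi(\sigma)$ count the zeros of $L(s,\Pi)$ with real part greater than $\sigma$ and imaginary part at most $1$ in absolute value. The log-free density theorem of Thorner and Zaman \cite{TZ21} states that
\[
\sum_{C(\Pi)\leq X}N_\Pi(\sigma)\ll_{n,F}X^{c(1-\sigma)}\qquad(X\geq2,\ 1/2\leq\sigma\leq1),
\]
for some $c=c(n,F)$. The sum is over unitary cuspidal $\Pi$ on $\GL_n/F$ whose central character is trivial on the diagonally embedded positive reals.

Let $R$ be as in Theorem \ref{A}. Suppose that $\pi$ is $R$-exceptional and $X^{1/2}<C(\pi)\leq X$, with $X$ large. Then some cuspidal constituent of $\Ad\pi$ has a zero within $2R/\log X$ of $1$. This constituent is self-dual and has conductor $X^{O(1)}$. By the density theorem there are $O_R(1)$ possibilities for it. Take $X=Q,Q^{1/2},Q^{1/4},\ldots$, and use convexity for bounded $C(\pi)$. This proves the first assertion of Corollary \ref{C}. If $\pi$ is not dihedral, then $\Ad\pi$ is cuspidal and determines $\pi$ up to twist \cite{Ram00}, which gives the second.

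For Corollary \ref{D}, take $\pi=\pi_0\otimes\xi$. Then $C(\pi)\asymp_{\pi_0}C(\xi)^2$, and $L(s,\Ad\pi)=L(s,\Ad\pi_0)$ has no zero in a fixed neighborhood of $1$. So $\pi$ is not $R$-exceptional once $C(\xi)$ is large, and Theorem \ref{A} applies. \qed

\end{document}
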